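# Schneider's Conjecture on Difference Bodies in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schneider conjectured in 1970 that ellipsoids minimize the volume of the $m$th-order difference body among convex bodies of given volume. We prove this conjecture, together with its equality case, for every $m\ge2$ in all sufficiently large dimensions. No symmetry or regularity is assumed. The volume in question is the Euler characteristic of a power for Wannerer's intersection product, and the proof combines two elementary ways of evaluating this volume.

## 1. Introduction

The higher-order difference bodies, defined by Schneider [18] in 1970, record when several translates of a convex body $K\subseteq\mathbb R^n$ have a point in common:
$$D^mK=\{(x_1,\dots,x_m): K\cap(x_1+K)\cap\dots\cap(x_m+K)\neq\emptyset\}.$$
The ratio $|D^mK|/|K|^m$ is an affine invariant. Schneider extended the Rogers–Shephard inequality by showing that simplices maximize it. If $m=1$ or $n=2$, then every centrally symmetric body minimizes it. For $n\ge3$ and $m\ge2$, he conjectured that the minimizers are the ellipsoids.

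The upper bound is now understood even term by term [9], but much less is known about the lower bound. Haddad, Langharst, Livshyts, and Putterman [10] proved a polar version of the conjecture and deduced the conjectured inequality up to a factor exponential in $nm$. They also showed that Steiner symmetrization can increase $|D^mK|$. For symmetric bodies in $\mathbb R^3$, the problem reduces to Petty's projection conjecture (see [10]), which was recently proved in that dimension [6]. Barthe's inequality [2] yields the lower bound $((m+1)^{m+1}/m^m)^{n/2}$, which for fixed $m$ is sharp only up to a power of $n$.

The problem is related to the intersection product $[P]\cdot[Q]=\int[P\cap(x+Q)]\,dx$ that Wannerer [19] introduced on the polytope algebra. If $\chi$ is the Euler characteristic, then $|D^mP|=\chi([P]^{m+1})$. This number can be evaluated in two ways. The product is the pullback of the exterior product along the diagonal [19, §6], so $|D^mK|$ is the volume of the projection of $K^{m+1}$ along the diagonal. Pairing with the last factor turns intersection into Minkowski addition [19, §4], so
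$$|D^mK|=\int\big|K-\big(K\cap(x_1+K)\cap\dots\cap(x_{m-1}+K)\big)\big|\,dx. \tag{1}$$
Both identities can be checked directly for all convex bodies; see also [8]. The first is suited to mass transport, and the second to the Brunn–Minkowski inequality.

### 1.1. Main results

Let $B$ be the euclidean unit ball. Convex bodies have nonempty interior.

**Theorem 1.1.** *For every $m\ge2$ there exists $n_0(m)$ such that, for $n\ge n_0(m)$, every convex body $K\subseteq\mathbb R^n$ satisfies*
$$\frac{|D^mK|}{|K|^m}\ge\frac{|D^mB|}{|B|^m}.$$
*Equality holds if and only if $K$ is an ellipsoid.*

Put $\mathcal R(K)=|D^mK|/|D^mB|$. We call $K$ *isotropic* if $|K|=|B|$, its centroid is the origin, and its covariance matrix is scalar. Every convex body has an isotropic affine image. Theorem 1.1 therefore follows from the next two statements, in which $n$ is large in terms of $m$.

**Theorem 1.2.** *If $K$ is isotropic and $\mathcal R(K)\le1$, then $|K\triangle B|\le(\log n)^{-20}|B|$.*

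**Theorem 1.3.** *If $K\neq B$ is isotropic and $|K\triangle B|\le(\log n)^{-20}|B|$, then $\mathcal R(K)>1$.*

Theorem 1.2 is proved in Sections 3 and 4. We adapt Lehec's stochastic proof [14] and Barthe's transport proof [2] of the reverse Brascamp–Lieb inequality, and we use stability ideas of Eldan and Mikulincer [7, 16]. Theorem 1.3 is proved in Sections 5 and 6, where the decisive gain comes from (1).

**Remark 1.4.** We do not compute $n_0(m)$, and the proof says nothing about dimensions below it.

## 2. Preliminaries

Throughout, $m\ge2$ is fixed, $p=m+1$, $N=nm$, and $\ell=\log n$. The positive constants $c,C$ depend only on $m$, and $o(1)$ refers to $n\to\infty$, uniformly in $K$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|$ is the operator norm. We write $\sigma$ for the uniform probability measure on $S^{n-1}$ and $\gamma$ for the standard Gaussian measure. The gauge of $K$ is $g$, and $f=g^{-n}$ on $S^{n-1}$.

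### 2.1. Configurations

Let $\pi\colon(\mathbb R^n)^p\to\mathcal X$ be the quotient by the diagonal, with the factors indexed by $0,\dots,m$. Up to a linear isomorphism, $D^mK$ is the body $DK=\pi(K^p)$. Its gauge is
$$W(x)=\min_y\max_i g(x_i+y).$$
Let $W_0$ be the gauge of $DB$. If $x$ has the cone probability measure of $\partial DB$, then $\mathcal R(K)=\mathbb E\,W(x)^{-N}$.

Almost every $x\in\partial DB$ has a unique representative $(u_0,\dots,u_m)\in B^p$ and a unique probability vector $t=t(x)$ with $\sum t_iu_i=0$. We call $u_i$ *active* if $t_i>0$. Active points are unit vectors. Given the active points, the others are independent and uniform in $B$.

The *shape* $\Gamma(x)$ is the Gram matrix of $x_1-x_0,\dots,x_m-x_0$. Given its shape, $x$ is a uniformly random rotation of a fixed configuration. Let $\Gamma_*$ be the shape of a regular simplex inscribed in a great sphere. Near $\Gamma_*$ all points are active, and $W_0^2$ and $t$ are smooth functions of $\Gamma$, homogeneous of degrees $1$ and $0$.

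**Lemma 2.1.** *Under the cone measure, $\mathbb P(|\Gamma-\Gamma_*|>\ell/\sqrt n)\le n^{-10}$. For fixed $\varepsilon,k>0$, the mean $\mathbb E[(\det\Gamma)^{-k};|\Gamma-\Gamma_*|>\varepsilon]$ is exponentially small in $n$.*

*Proof.* Under the uniform measure on $DB$, the shape has density proportional to $(\det\Gamma/\det\Gamma_*)^{(n-m-1)/2}$ on a convex body $\mathcal C$ that does not depend on $n$. On $\mathcal C$ we have $\operatorname{tr}(\Gamma_*^{-1}\Gamma)\le m$, and hence $\det\Gamma/\det\Gamma_*\le e^{-c|\Gamma-\Gamma_*|^2}$. Integration over $(1-\frac1n)\Gamma_*+\frac1n\mathcal C$ shows that the normalizing constant is at least $n^{-C}$. To pass to the cone measure, condition on $W_0\ge1-1/N$. This event has probability at least $1/2$ and is independent of the direction of $x$. ∎

### 2.2. Spherical harmonics

Let $\phi_l$ be the component of degree $l$ of $\phi\in L^2(\sigma)$. Let $(u,u')$ be a uniformly random pair of unit vectors with $u\cdot u'=s$, and let $e$ be a random unit vector orthogonal to both. The Funk–Hecke formula and its derivative give
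$$\mathbb E\,\phi(u)\psi(u')=\sum_lP_l(s)\langle\phi_l,\psi_l\rangle,\qquad \mathbb E\,\partial_e\phi(u)\,\partial_e\phi(u')=\sum_lP_l'(s)\|\phi_l\|_2^2. \tag{2}$$
Here $P_l(s)=\mathbb E(s+i\sqrt{1-s^2}\,\zeta)^l$, where $\zeta$ is a coordinate on $S^{n-2}$. Moreover, $P_l'(1)=l(l+n-2)/(n-1)$, and $P_l'/P_l'(1)$ is the polynomial $P_{l-1}$ of dimension $n+2$. Thus, uniformly in $l\ge1$ and $|s|\le s_0<1$,
$$P_l(s)=s^l+o(1),\qquad P_l'(s)/P_l'(1)=s^{l-1}+o(1). \tag{3}$$
Hypercontractivity [3] gives $\|\phi_l\|_2\le2^{l/2}\|\phi\|_{3/2}$. Together with (3), this shows that if $|\phi|\le C\mathbf 1_{\mathcal S}$ and $\sigma(\mathcal S)=o(1)$, then
$$|\mathbb E\,\phi(u)\psi(u')|\le o(1)\,\sigma(\mathcal S)^{1/2}\|\psi\|_2. \tag{4}$$

### 2.3. Log-concave measures

On positive definite matrices we use the distance $d(A,A')=|\log(A^{-1/2}A'A^{-1/2})|$. It is invariant under congruences and dominates $|\log A-\log A'|$. We write $\operatorname{Ent}$ for entropy relative to $\gamma$ and $\mathcal W_2$ for the Wasserstein distance. We need the following results.

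**(A)** A log-concave measure has Poincaré constant at most $C\ell\,\|\mathrm{Cov}\|$ [12]. Its $L^2$ and $L^4$ norms are equivalent on quadratic polynomials, with absolute constants [5]. A centered convex body with covariance $s^2I$ lies between $sB$ and $(n+1)sB$ [11].

**(B)** The deficit $\delta(\mu)=2\operatorname{Ent}\mu-\mathcal W_2^2(\mu,\gamma)$ is nonnegative, by Talagrand's inequality. If $\mu$ has mean $b$ and Poincaré constant at most $\kappa$, where $\kappa\ge1$, then $\operatorname{Ent}\mu\le|b|^2/2+8\kappa\,\delta(\mu)$ [16, Theorem 1].

**(C)** Let $T$ be the Brenier map from $\nu=e^{-U}dx$ to $e^{-V}dx$, where $U,V$ are finite convex functions on $\mathbb R^n$. Then $T$ is $C^1$. The law of $\nabla T$ under $\nu$ satisfies the Poincaré inequality for the distance $d$ with constant $4$ [13, §5]. If $\nabla^2U\preceq\alpha I$ and $V-\beta|x|^2/2$ is convex, then $\nabla T\preceq\sqrt{\alpha/\beta}\,I$ [4].

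**(D)** If $\nabla^2U\succeq I/2$, then $\mathbb E|F-\mathbb EF|\le C\,\mathbb E|\nabla F|$ under $e^{-U}dx$ [1].

## 3. An entropy bound

Suppose $|K|=|B|$, and let $Y$ have the cone measure of $\partial K$. The probability measure $\mu=(2\pi)^{-n/2}e^{-g^2/2}dx$ satisfies
$$h(K):=\operatorname{Ent}\mu=\tfrac n2(\mathbb E|Y|^2-1)\ge\int f\log f\,d\sigma .$$

**Proposition 3.1.** *If $K$ is isotropic and $\mathcal R(K)\le1$, then $h(K)\le C\ell^4$.*

*Proof.* Let $D_2K=\{x:\min_y\sum g(x_i+y)^2\le p\}$. This set is covered by $n^C$ bodies $\pi(r_0K\times\dots\times r_mK)$ in which the mean of the $r_i$ is at most $1+1/n$. Averaging over cyclic permutations and applying the Brunn–Minkowski inequality, we see that each has volume at most $e^m|DK|$. Since $DB\subseteq D_2B$,
$$\log(|D_2K|/|D_2B|)\le C\ell. \tag{5}$$

Let $F\gamma$ be the dilate of $\mu$ with covariance $I$. Its entropy is $\hat h=\frac n2\log(1+2h/n)$. Its Föllmer process $dX_t=dB_t+v_t\,dt$ has the following properties [14, 16]:

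- $X_1$ has law $F\gamma$, and $\hat h=\frac12\mathbb E\int_0^1|v_t|^2dt$.
- $v_t$ is a function of $X_t$ with derivative $H_t$, and $v_t=\int_0^tH_s\,dB_s$.
- $\mathbb EH_t=-J_t$, where $J_t=\mathbb E\,v_t\otimes v_t$.
- $X_t$ has Poincaré constant at most $t\kappa$, where $\kappa=C\ell$ by (A).

Drive $p$ copies $X^i$ by standard Brownian motions with pairwise correlation $-1/m$, so that their sum is zero. Denote averages over $i$ by a bar. Identify $\mathcal X$ with $\{\sum x_i=0\}$, with squared norm $\frac mp\sum|x_i|^2$. Then $(X^i-\bar X)_i$ is a standard Brownian motion with drift $(v^i-\bar v)_i$. By Girsanov's theorem, its endpoint has relative entropy at most $m\hat h-\frac m2\mathbb E\int|\bar v|^2$. The function
$$\Psi(x)=\frac mp\max_y\sum_i\Big(\log F(x_i+y)-\tfrac12|x_i+y|^2+\tfrac12|x_i|^2\Big)$$
satisfies $\int e^\Psi d\gamma_{\mathcal X}=|D_2K|/|D_2B|$. The Gibbs variational principle, with $y=\bar X_1=\int_0^1\bar v$, gives
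$$\log\frac{|D_2K|}{|D_2B|}\ge\frac m2\,\mathbb E\Big[\int_0^1|\bar v|^2-\Big|\int_0^1\bar v\Big|^2\Big]=\frac m2\int_0^1t(1-t)\frac{d}{dt}\mathbb E|\bar v_t|^2\,dt.$$
The derivative equals $\frac1p(\mathbb E|H_t|^2-\mathbb E\langle H^0_t,H^1_t\rangle)$. Two of the Brownian motions have maximal correlation $1/m\le1/2$, so this is at least $\frac1{2p}\operatorname{Var}H_t$. By (5),
$$\int_0^1t(1-t)\operatorname{Var}H_t\,dt\le C\ell. \tag{6}$$

The matrix $\Sigma_t=I+(1-t)H_t$ equals $\operatorname{Cov}(X_1|X_t)/(1-t)$, and it is the derivative of $\mathbb E[X_1|X_t]$. Log-concavity gives $\Sigma_t\preceq I/t$. The Poincaré inequality yields
$$I-(1-t)\mathbb E\Sigma_t=\operatorname{Cov}(\mathbb E[X_1|X_t])\preceq t\kappa\,\mathbb E\Sigma_t^2\preceq\kappa\,\mathbb E\Sigma_t.$$
Hence $(1-t)\|J_t\|\le1-1/(2\kappa)$.

The increasing function $j=\operatorname{tr}J_t$ satisfies $j'=\operatorname{Var}H_t+|J_t|^2$. It also satisfies $j\le t\kappa j'$, again by the Poincaré inequality. Put $t_0=1/(8\kappa)$. For $t\le2t_0$ these relations give $j\le\operatorname{Var}H_t$, so $j(t_0)\le C\ell^3$ by (6). Finally,
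$$((1-t)j)'\le(1-t)\operatorname{Var}H_t-j/(2\kappa).$$
Integration over $[t_0,1)$ gives $2\hat h=\int_0^1j\le C\ell^4$. ∎

**Lemma 3.2.** *Under the same assumptions there is a convex body $K'$ with $|K'|=|B|$ and the following properties.*

(a) *$|K\triangle K'|\le C\ell^{-200}|B|$ and $\mathcal R(K')\le1+C\ell^{-200}$.*

(b) *$K'\subseteq(1+\ell^C/n)B$, and $g_{K'}^2-\frac12n^{-10}|x|^2$ is convex.*

(c) *$h(K')\le C\ell^4$, and the cone measure of $K'$ satisfies $\sqrt n|\mathbb EY|+|n\,\mathbb EY\otimes Y-I|\le\ell^{-99}$.*

*Proof.* Put $r=\exp(\ell^{205}/n)$. Markov's inequality, applied to $(\log f)_+$ under $f\sigma$, gives $|K\setminus rB|\le\ell^{-200}|B|$. Take the body with squared gauge $\max(g^2,|x|^2/r^2)+n^{-10}|x|^2$, and dilate it to have volume $|B|$. Then (a) and (b) hold, and $h$ increases by at most $1$.

By (A), linear and quadratic forms with coefficients of norm one have variance at most $C\ell$ on $\sqrt nK$. Removing a fraction $2\ell^{-200}$ of the volume changes their means by at most $C\ell^{-99.5}$. This proves (c). ∎

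## 4. Transport along the diagonal

In this section we prove Theorem 1.2. We replace $K$ by the body of Lemma 3.2.

### 4.1. Thin shells

For $L\in\{4,n^{1/10}\}$ define probability measures
$$\nu_L=e^{-\theta(|x|^2)}dx,\qquad\mu_L=e^{-\theta(g(x)^2)}dx,\qquad\theta(s)=\frac s2+\log\cosh\frac{s-n}L+\text{const}.$$
The function $\theta$ is convex and $|\theta'-\frac12|\le1/L$. Under $\nu_L$, the variable $s=|x|^2-n$ has density at most $CL^{-1}e^{-|s|/L}$. For $|s|\le\sqrt n$ the density is at least $cL^{-1}e^{-|s|/L}$.

Let $T$ be the Brenier map from $\nu_L$ to $\mu_L$. For $\xi$ with law $\nu_L$ write
$$A=\nabla T(\xi),\qquad w=T\xi-\xi,\qquad\rho=|\xi|,\qquad\rho'=g(T\xi).$$
By (C) and the Monge–Ampère equation,
$$A\preceq n^6I,\qquad\log\det A=\theta(\rho'^2)-\theta(\rho^2),\qquad\mathbb E\log\det A=0. \tag{7}$$

**Lemma 4.1.** *The following estimates hold.*

(a) *$\mathbb E|w|^2\le\mathcal W_2^2(\mu,\gamma)+n^{-1/3}\le C\ell^4$.*

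(b) *$\mathbb E|\rho'^2-\rho^2|+\mathbb E|w\cdot\xi|\le\sqrt L\,\ell^C$.*

(c) *$\mathbb E\operatorname{tr}(A-I)=h-\frac12\mathbb E|w|^2+O(\ell^C/\sqrt L)$, and $\mathbb E\|A\|\le2+2\,\mathbb E\operatorname{tr}(A-I)$.*

*Proof.* Let $\omega$ be the Wasserstein distance between the law of $Y$ and $\sigma$. The variable $n\log|Y|$ is at most $\ell^C$, and it is below $-s$ with probability at most $e^{-s}$. Thus $\mathbb E(|Y|^2-1)^2\le\ell^C/n^2$. For a unit vector $u$,
$$|\rho'Y-\rho u|^2\ge\rho\rho'|Y-u|^2+\tfrac12(\rho'-\rho)^2-\tfrac12\rho'^2(|Y|^2-1)^2 .$$
We have $\rho\rho'\ge n-CL\ell$ outside an event of probability $n^{-10}$. Comparison with the coupling in which $\rho'=\rho$ gives
$$(n-CL\ell)\,\omega^2+\tfrac12\mathbb E(\rho'-\rho)^2-\ell^C/n\le\mathbb E|w|^2\le(n+CL)\,\omega^2.$$
The lower bound also applies to the optimal coupling of $\mu$ and $\gamma$, with $\sqrt n$ in place of $L$. With (B), this proves (a). It also gives $\mathbb E(\rho'-\rho)^2\le L\ell^C/n$, and (b) follows from $2w\cdot\xi=\rho'^2|Y|^2-\rho^2-|w|^2$.

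The same identity and the integration by parts $\mathbb E\operatorname{div}w=2\,\mathbb E\,\theta'(\rho^2)\,w\cdot\xi$ give the first part of (c). The second part follows from $\lambda\le2+2(\lambda-1-\log\lambda)$ and (7). ∎

### 4.2. A comparison of volumes

For a positive probability vector $t$ and $x\in\mathcal X$, put $\xi_i=x_i-\sum_jt_jx_j$ and
$$\Phi_t(x)=\pi(T\xi_0,\dots,T\xi_m).$$
A subscript $i$ will denote evaluation at $\xi_i$. If $\Phi_tx=\Phi_tx'$, then $\sum t_i\langle T\xi_i-T\xi_i',\xi_i-\xi_i'\rangle=0$, so $x=x'$ by strict monotonicity. The Jacobian of $\Phi_t$ is
$$\prod_i\det A_i\cdot\det\Big(\sum_it_iA_i^{-1}\Big)=:e^S\prod_i(\det A_i)^{1-t_i}.$$
Let $e^{\lambda_k}$ be the eigenvalues of $A_0^{-1}A_1$. If $t_0,t_1\ge c$, concavity of $\log\det$ gives
$$S\ge c\sum_k\log\cosh(\lambda_k/2)\ge c\min\{d(A_0,A_1),d(A_0,A_1)^2\}. \tag{8}$$

A single choice of $t$ would lose a power of $n$, so we let $t$ follow the shape of $x$. Define
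$$\Omega(b)=\Big\{(x,t):|W_0(x)^2-n|\le b,\ \textstyle\sum t_i=1,\ |t-t(x)|\le b/n\Big\}.$$
Take $b=C_1L\log\ell$ with $C_1$ large. Sample $(x,t)\in\Omega(b)$ with density proportional to $W_0^{-N}$, conditioned on the shape of $x/W_0(x)$ being within $\ell/\sqrt n$ of $\Gamma_*$.

Given this shape, the vector with coordinates $s_i=\rho_i^2-n$ is a function of $(W_0^2-n,\,n(t-t(x)))$ that is $C^1$-close to a fixed linear isomorphism. Its density is therefore supported in $[-Cb,Cb]^p$, is at most $Cb^{-p}$, and is at least $cb^{-p}$ on $[-cb,cb]^p$. In particular, the law of each $\xi_i$ is at most $\ell^C\nu_L$. We fix $C_1$ so that $\nu_L(|s|>cb)\le\ell^{-200}$.

**Lemma 4.2.** *There is an event $\mathcal G$ of probability at least $1-\ell^{-300}$ on which $|w_i|\le\ell^C$, $|\rho_i'^2-\rho_i^2|\le\sqrt L\,\ell^C$, and $|\rho_i'^2-n|\le Cb$, and for which*
$$\mathbb E\Big[e^S\prod_i(\det A_i)^{1-t_i}\Big(\frac{W_0(x)}{W(\Phi_tx)}\Big)^N;\mathcal G\Big]\le\Big(1+\frac{\ell^C}{\sqrt L}\Big)^p\mathcal R(K). \tag{9}$$

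*Proof.* Rotation invariance gives $\mathbb E|w_i\cdot\xi_j|\le C\,\mathbb E(|w_i\cdot\xi_i|+|w_i|)$. By Lemma 4.1, Markov's inequality, and the exponential tail of $\rho'^2-n$, the listed bounds and the bounds $|w_i\cdot\xi_j|\le\sqrt L\,\ell^C$ hold on such an event.

On $\mathcal G$ we then have $|\Gamma(\Phi_tx)-\Gamma(x)|\le\sqrt L\,\ell^C$. Hence the injective map $(x,t)\mapsto(\Phi_tx,t)$ sends $\mathcal G$ into $\Omega(b')$, where $b'=b+\sqrt L\,\ell^C$. In polar coordinates,
$$\int_{\Omega(b')}W^{-N}=\mathcal R(K)\int_{\Omega(b')}W_0^{-N},$$
and the last integral is proportional to $b'^m\log\frac{n+b'}{n-b'}$. A change of variables and Lemma 2.1 give (9). ∎

Let $A_*$ minimize $\mathbb E\,d(A,A_*)^2$. Put $\tilde A=A_*^{-1/2}AA_*^{-1/2}$, $Z=\log\tilde A$, and $d_*=|Z|=d(A,A_*)$. The first-order condition for the minimum is $\mathbb EZ=0$.

**Lemma 4.3.** *Let $r\ge1$ and $\ell^{-200}\le\varepsilon\le\ell^{-1/2}$. If $\mathbb E\min(1,d(A_0,A_1)^2/r^2)\le\varepsilon$, then $\mathbb Ed_*\le Cr\sqrt\varepsilon\log\ell$.*

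*Proof.* The kernel $k(\xi,\xi')=1-\exp(-|Z(\xi)-Z(\xi')|^2/r^2)$ is a squared Hilbert space distance, and $\mathbb Ek(\xi_0,\xi_1)\le\varepsilon$. The directions of $\xi_0$ and $\xi_1$ have inner product close to $-1/m$. By (2) and (3), making them independent at fixed radii multiplies the mean of $k$ by at most $4$. The density bounds for $(s_0,s_1)$ now give $\mathbb Ek(\xi,\xi')\le C\varepsilon\log^2\ell$ for independent samples from $\nu_L$.

Hence there is a matrix $M$ with $\mathbb E\min(1,|Z-M|^2/r^2)\le C\varepsilon\log^2\ell$. The variable $|Z-M|$ has median at most $r$ and, by (C), variance at most $4$. The Cauchy–Schwarz inequality gives $\mathbb E|Z-M|\le Cr\sqrt\varepsilon\log\ell$. Finally, $|M|=|\mathbb E(Z-M)|$. ∎

**Lemma 4.4.** *Let $s\ge1$. If $\mathbb P(d_*\ge s)\le\varepsilon\le1/(4\ell)$, then*
$$\mathbb E[e^{(1-1/\ell)d_*};d_*\ge s]\le C\ell^2e^s\varepsilon\qquad\text{and}\qquad A_*\succeq c\,(\ell e^s\,\mathbb E\|A\|)^{-2}I.$$

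*Proof.* Put $2\alpha=1-1/\ell$. Apply (C) to bounded truncations of $\phi=(e^{\alpha d_*}-e^{\alpha s})_+$. Since $(\mathbb E\phi)^2\le\varepsilon\|\phi\|_2^2$, we get
$$(1-4\alpha^2-\varepsilon)\|\phi\|_2^2\le2e^{\alpha s}\sqrt\varepsilon\,\|\phi\|_2+e^{2\alpha s}\varepsilon .$$
The first claim follows.

For a unit vector $v$, the variable $T\xi\cdot v$ is log-concave with variance $1+o(1)$. Hence (D) gives $c\le(\mathbb E|Av|)^2\le\mathbb E\|A\|\,\mathbb E\langle Av,v\rangle$. By (7), $\langle Av,v\rangle\le n^{6/\ell}(e^{d_*}\langle A_*v,v\rangle)^{2\alpha}$. The second claim now follows from the first. ∎

### 4.3. The surface area

**Proposition 4.5.** *The surface area of $K$ is at most $n^{1+o(1)}|K|$.*

*Proof.* Take $L=4$. We have $W(\Phi_tx)\le\max\rho_i'$, and on $\mathcal G$ all $\rho_i^2$ and $\rho_i'^2$ are $n+O(\log\ell)$. Thus (7) and (9) give $\mathbb E[e^S;\mathcal G]\le\ell^C$. By (8), Lemma 4.3 applies with $r=\sqrt\ell$ and $\varepsilon=C\ell^{-1}\log^2\ell$. Since $\operatorname{Var}d_*\le4$, Lemma 4.4 applies with $s=5\sqrt\ell$. Consequently, $A\succeq n^{-o(1)}I$ with probability $1-o(1)$.

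Let $G$ be a standard Gaussian vector and put $\bar T(\xi)=\mathbb E_GT(\xi+G/\sqrt n)$. If $\xi$ is uniform in the shell $\{n-1\le|\xi|^2\le n\}$, the Gaussian tail bound shows that the law of $\xi+G/\sqrt n$ is at most $C\nu_4$. By (7), Markov's inequality, and concavity of $\log\det$, on half of this shell we have
$$\det\nabla\bar T\ge c,\qquad\nabla\bar T\succeq n^{-o(1)}I,\qquad\mathbb E_G\big|g(T(\xi+G/\sqrt n))-\sqrt n\big|\le C/\sqrt n.$$

Gaussian integration by parts gives
$$\bar T(\xi)+n^{-1/2}\nabla\bar T(\xi)y=\mathbb E_G[(1+G\cdot y)\,T(\xi+G/\sqrt n)].$$
Let $|y|\le1/\ell$. Then the weight lies in $[0,2]$ outside an event of probability $2e^{-\ell^2/2}$. That event contributes negligibly, because $T$ and $g$ are $n^C$-Lipschitz. So the point above lies in $K_1=(\sqrt n+C/\sqrt n)K$.

Since $\bar T$ is injective, the inner parallel body of $K_1$ at some distance $\varepsilon=n^{-1/2-o(1)}$ has volume at least $c|K_1|$. The volume of inner parallel bodies is log-concave in the distance. Hence the surface area of $K_1$ is at most $C|K_1|/\varepsilon$. ∎

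### 4.4. The sharp comparison

From now on $L=n^{1/10}$.

**Lemma 4.6.** *On $\mathcal G$, outside an event of probability $n^{-c}$, we have $W(\Phi_tx)^2\le\sum t_i\rho_i'^2+n^{-c}$.*

*Proof.* Put $V=\theta(g^2)$. Proposition 4.5 gives $\int|\nabla e^{-V}|\le n^{1/2+o(1)}$. Let $X$ have law $\mu_L$, and let $v$ be an independent uniform unit vector. Integration along segments and the coarea formula give, respectively,
$$\mathbb E\big(1-e^{V(X)-V(X\pm n^{-1/3}v)}\big)_+\le n^{-1/3+o(1)},\qquad\mathbb E\sup_{|z|\le n^{-2/3}}\big(1-e^{V(X)-V(X+z)}\big)\le n^{-1/6+o(1)}.$$

Let $P$ be the span of $\xi_0,\dots,\xi_m$, and let $e_1,\dots,e_{m-1}$ be a random orthonormal basis of $P\cap\xi_i^\perp$. Given $\xi_i$, each $e_k$ is uniform in $\xi_i^\perp$. Tilting it randomly towards $\pm\xi_i$ produces a uniform unit vector $v_k$ that is independent of $\xi_i$ and satisfies $|v_k-e_k|\le n^{-2/5}$ with probability $1-n^{-c}$. By convexity, outside an event of probability $n^{-c}$,
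$$g(T\xi_i+z)^2\le\rho_i'^2+n^{-c}\quad\text{for all }z\in\operatorname{conv}\big(\{\pm n^{-1/3}v_k\}_k\cup n^{-2/3}B\big). \tag{10}$$

Choose $\bar\rho$ so that the numbers $\beta_i=\bar\rho/\rho_i'-1$ satisfy $\sum t_i\rho_i^2\beta_i=0$. Then $|\beta_i|\le Cb/n$, and there is $y\in P$ with $y\cdot\xi_i=\beta_i\rho_i^2$ for all $i$ and $|y|\le Cb/\sqrt n$. We have
$$T\xi_i+y=(1+\beta_i)(T\xi_i+z_i),\qquad z_i=\frac{(y-\beta_i\xi_i)-\beta_iw_i}{1+\beta_i}.$$
Since $y-\beta_i\xi_i\in P\cap\xi_i^\perp$, the vector $z_i$ lies in the set in (10). Thus $W(\Phi_tx)^2\le\bar\rho^2+2n^{-c}$. Finally,
$$\bar\rho^2=\sum t_i(1+\beta_i)^2\rho_i'^2=\sum t_i\rho_i'^2+O(b^2/n).\qquad∎$$

*Proof of Theorem 1.2.* Put $\Delta_i=\rho_i'^2-\rho_i^2$ and note that $\sum t_i\rho_i^2\le W_0(x)^2$. By (7) and Lemma 4.6, outside the exceptional event the logarithm of the integrand in (9) is at least
$$S+\tfrac12\sum(1-t_i)\Delta_i-\tfrac m2\sum t_i\Delta_i-n^{-c}.$$
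The two sums cancel up to $n^{-c}$, because $|1-pt_i|\le C\ell/\sqrt n$. Hence $\mathbb E\min(1,S)\le C\ell^{-200}$. By (8) and Lemma 4.3, $\mathbb Ed_*\le\ell^{-99}$.

Lemma 4.4 with $s=1$ shows that $\tilde A\preceq n^7I$. Both $|\tilde A-I|$ and $\operatorname{tr}(\tilde A-I-Z)$ are therefore at most
$$\min\{e^{d_*}-1,\ n^8(1+d_*)\}\le Ce^{(1-1/\ell)d_*},$$
and they are at most $Cd_*$ when $d_*\le1$. By the same lemma, their means are at most $C\ell^{-97}$.

Put $\bar A=\mathbb EA$. We have $\det A_*=1$ by (7), and $\|A_*\|\le C\,\mathbb E\|A\|\le C\ell^4$. It follows that
$$\log\det\bar A\le\mathbb E\operatorname{tr}(\tilde A-I)\le\ell^{-92},\qquad\mathbb E|A-\bar A|\le\ell^{-92}.$$

Let $v$ be a unit vector. The variable $(T\xi-\mathbb ET\xi-\bar A\xi)\cdot v$ has $L^1$ norm at most $C\ell^{-92}$ by (D), and $L^4$ norm at most $C\ell^4$. Its $L^2$ norm is thus at most $C\ell^{-28}$. Lemma 3.2(c) now gives $|\bar Av|=1+O(\ell^{-28})$. Hence $\|\bar A-I\|\le C\ell^{-28}$ and $\|\mathbb Ew\otimes w\|\le C\ell^{-56}$. Since $\mathbb E|w|^2\le C\ell^4$, we get $|\mathbb Ew\otimes w|\le C\ell^{-26}$.

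The matrix $\bar A-I=2\,\mathbb E\,\theta'(\rho^2)\,w\otimes\xi$ differs from $\mathbb Ew\otimes\xi$ by $O(\ell^2/L)$ in Hilbert–Schmidt norm. Expanding $\mathbb E\,T\xi\otimes T\xi-\mathbb E\,\xi\otimes\xi$ and using Lemma 3.2(c) once more, we obtain $|\bar A-I|\le C\ell^{-26}$. Therefore
$$\operatorname{tr}(\bar A-I)\le\log\det\bar A+C|\bar A-I|^2\le C\ell^{-52}.$$

By Lemma 4.1, $\delta(\mu)\le C\ell^{-52}$. Then (A) and (B) give $h\le C\ell^{-51}$. Pinsker's inequality yields $|K\triangle B|/|B|=\int|f-1|\,d\sigma\le C\ell^{-25}$, and Lemma 3.2(a) transfers this bound to the original body. ∎

## 5. Truncation of the radial function

In this section $K$ is as in Theorem 1.3. By Borell's lemma its covariance is comparable to $I/n$, so $cn^{-1/2}B\subseteq K\subseteq C\sqrt nB$.

**Lemma 5.1.** *There is an absolute constant $M\ge2$ such that $\int(f-M)_+d\sigma=o(H)$, where $H=\int\min(1,(f-1)^2)\,d\sigma$.*

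*Proof.* Put $\delta=|K\setminus B|/|B|=e^{-k}$, so that $\delta^2\le H\le2\delta$. We use displacement interpolation [15] twice.

Suppose that $K\cap\{1+\beta\le|y|\le1+2\beta\}$ has volume $e^{-1/\tau}|B|$. Let $T$ be the Brenier map from $B$ onto this set, let $x$ be uniform in $B$, and put $Z=(1-\tau)x+\tau Tx$. The density of $Z$ is at most $e/|B|$, and $Z\in K$ whenever $x\in K$. Hence $\mathbb P(|Z|>1)\le4\delta$.

The inequality of arithmetic and geometric means gives
$$\mathbb E\,x\cdot Tx\ge\tfrac12\mathbb E(1-|x|^2)\operatorname{div}T\ge e^{-1/(n\tau)}\,\mathbb E|x|^2 .$$
With $\beta'=2\beta+\beta^2$, it follows that $\mathbb E|Z|^2\ge1+\tau^2\beta'-C/n$, while $|Z|^2\le1+4\tau\beta'$. So either $\tau^2\beta\le C/n$ or $\tau\le32\delta$. Summing over at most $C\ell$ dyadic values of $\beta$, we get
$$|K\setminus(1+Ck^2/n)B|\le\delta^3|B|.$$
The function $r\mapsto|K\cap rB|^{1/n}$ is concave. Its tangent at $M^{1/n}$ gives
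$$\int(f-M)_+d\sigma\le\delta^3+Ck^2\eta,\qquad\eta:=\sigma(f\ge M)\le H. \tag{11}$$

Assume $\eta>0$. Let $Z_s$ be the displacement interpolation from $\gamma$ conditioned on the cone over $\{f\ge M\}$ to $\gamma$. The law of $Z_s$ is at most $\eta^{s-1}\gamma$, and $\mathbb E|Z_1-Z_0|^2\le2\log(1/\eta)$ by (B).

Take $s=(\log(1/\eta))^{-1/2}$. With probability at least $3/4$ we have $|Z_s-Z_0|\le4$ and $\sqrt n/2\le|Z_0|\le2\sqrt n$. In that case $|Z_0|+|Z_{2s}|-2|Z_s|\le C/\sqrt n$. If $f\in[\frac12,2]$ in the directions of both $Z_s$ and $Z_{2s}$, then $2g(Z_s)\le g(Z_0)+g(Z_{2s})$ forces $\log M\le C$. Choose $M$ larger than this. Since $\sigma(f\notin[\frac12,2])\le4H$, we obtain $3/4\le8H\eta^{s-1}$. Thus $\eta\le CHe^{-\sqrt k/2}$, and (11) finishes the proof. ∎

**Corollary 5.2.** *Replace $K$ by $K\cap M^{1/n}B$ and redefine $H=\|f-1\|_2^2$. Then $f\le M$, $0<H\le C\ell^{-20}$, $g$ is $C\sqrt n$-Lipschitz, and*
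$$\int f\,d\sigma=1-o(H),\qquad\|f_1\|_2^2+\|f_2\|_2^2=o(H).$$

*Proof.* Only the last claim needs an argument. Let $\psi$ be a homogeneous harmonic polynomial of degree $l\in\{1,2\}$ with norm one in $L^2(\sigma)$. On the original body it has mean zero by isotropy, and $L^4$ norm at most $C\sqrt\ell$ by (A). By Hölder's inequality, its integral over the truncated body is $O(\sqrt\ell H^{3/4})|B|=o(\sqrt H)|B|$. This integral equals $\frac n{n+l}|B|\int f^{1+l/n}\psi\,d\sigma$, and $|f^{1+l/n}-f|\le C|f-1|/n$. ∎

## 6. The local case

Let $K$ be the truncated body of Corollary 5.2. On the sphere put $a=\log g$ and $\tilde a=\min(a,\tau)$, where $\tau=M'/n$ and $M'\ge\log M$ is a large constant depending on $m$. We call a unit vector $u$ a *hole* if $a(u)>\tau/2$. Then
$$|\tilde a|\le\tau,\qquad n^2\|\tilde a\|_2^2+n\Big|\int\tilde a\,d\sigma\Big|+\sigma(\text{holes})\le CH. \tag{12}$$
Put $Q=\mathbb E(\partial_e\tilde a(u))^2$, where $(u,e)$ is a random orthonormal pair.

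**Proposition 6.1.** $\mathcal R(K)\ge1+c\sqrt n\,Q-C\ell H$.

**Proposition 6.2.** *If $Q=o(H)$, then $\mathcal R(K)\ge1+cH$.*

*Proof of Theorem 1.3.* If the original body had $\mathcal R\le1$, so would its truncation. Proposition 6.1 would then give $Q=o(H)$, and Proposition 6.2 would give $\mathcal R>1$, a contradiction. ∎

### 6.1. Irregular shapes

Define
$$\Lambda(u,e)=\sup_{\theta\neq0}\frac{|\tilde a(u\cos\theta+e\sin\theta)-\tilde a(u)|}{|\theta|}.$$
The Hardy–Littlewood inequality on great circles gives $\mathbb E\Lambda(u,e)^2\le CQ$.

Let $(u_0,\dots,u_m)$ be a configuration with span $P$. Let $\Lambda$ be the sum of $\Lambda(u_i,e)$ over the active points $u_i$ and over equivariantly chosen orthonormal bases of $P\cap u_i^\perp$. Put $a_i=\tilde a(u_i/|u_i|)$ and $\alpha=\sum|a_i|$. Given the shape, $\mathbb E\Lambda^2\le CQ$ and $n^2\mathbb E\alpha^2\le CH$.

Suppose that $u_i$ is active and is not a hole. If $z\in P$, $|z|\le c$, and $\Lambda|z|\le c\tau$, then
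$$g(u_i+z)\le1+a_i+u_i\cdot z+C(\Lambda|z|+|z|^2+a_i^2). \tag{13}$$
To see this, write $u_i+z$ as $1+u_i\cdot z$ times a convex combination of points $u_i\pm se$, where $e$ runs over the basis and $s\le C|z|$. In the directions of these points we have $\tilde a<\tau$, and so $a=\tilde a\le a_i+\Lambda s$.

**Lemma 6.3.** *Let $\omega\colon\mathcal X\to[0,1]$ be a function of the shape that equals $1$ in a fixed neighborhood of $\Gamma_*$. Assume that $r\mapsto\omega(rx)$ is $C$-Lipschitz on $(0,2]$ for $x\in\partial DB$. Then*
$$\int_{DK}(1-\omega)\ge\int_{DB}(1-\omega)-e^{-cn}(H+Q)|DB|.$$

*Proof.* The left side equals $|DB|\,\mathbb EF_x(1/W(x))$, where
$$F_x(s)=\int_0^{s_+}(1-\omega(rx))Nr^{N-1}dr.$$
Let $\Delta\ge c\det\Gamma$ be the Gram determinant of the active simplex. Put $\kappa=Cn^2/\Delta$ and $\bar a=\sum t_ia_i$. Choose $z\in P$ with $u_i\cdot z=\bar a-a_i$ for the active points and $|z|\le\kappa\alpha/n$.

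Suppose that $\kappa(\alpha+\Lambda)\le1$. Then there are no holes. Using (13) for the active points and the Lipschitz bound on $g$ for the others, we get $W\le1+\bar a+\mathcal E$, where
$$\mathcal E=C\kappa^2(\alpha^2+\Lambda^2)+\sum_{u_j\text{ inactive}}(\kappa\alpha-1+|u_j|)_+ .$$
Consequently,
$$F_x(1/W)\ge F_x(1)-F_x'(1)\bar a-Cn^2\mathcal E.$$
This inequality is trivial when $\kappa(\alpha+\Lambda)>1$.

For shapes near $\Gamma_*$, the function $F_x$ and its first two derivatives are exponentially small on $(-\infty,1+C/n]$. There the factor $Cn^2$ can be replaced by $e^{-cn}$. For the other shapes, first integrate over $|u_j|$, which has density at most $n$. This bounds each term of the last sum in $\mathcal E$ by $n\kappa^2\alpha^2$. Now average over rotations, and apply (12) and Lemma 2.1. ∎

### 6.2. The gradient estimate

**Lemma 6.4.** *Let $\psi$ be periodic with $\psi''\ge-2$, and let $R\ge100$. The function*
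$$k(u)=\sup_s\big[\psi(u+s)-\psi(u)-s\psi'(u)-Rs^2\big]$$
*satisfies $\int k\le CR^{-2}\int\psi'^2$.*

*Proof.* By symmetry it suffices to treat $s>0$. Let $r$ be dyadic, let $s\in(r/2,r]$, and put $J_r=\psi'(u+r)-\psi'(u)$. The bracket is at most $s(J_r+2r)-Rs^2$. Its positive part is therefore at most $2rJ_r\mathbf 1_{J_r\ge Rr/4}$.

Let $q=\operatorname{sign}(\psi')(|\psi'|-Rr/16)_+$. If $J_r\ge Rr/4$, then $J_r\le2(q(u+r)-q(u))$. The total increase of $q$ equals its total decrease, which is at most $2|\{|\psi'|>Rr/16\}|$. So the scale $r$ contributes at most $8r^2|\{|\psi'|>Rr/16\}|$ to the integral. Summing over $r$ proves the lemma. ∎

*Proof of Proposition 6.1.* Apply Lemma 6.3 with $\omega$ the indicator of the cone over the shapes near $\Gamma_*$. It then suffices to bound $\mathbb EW^{-N}$ for one such shape.

Let $e$ be a random unit vector orthogonal to $P$. Put
$$\psi_i(\theta)=a(u_i\cos\theta+e\sin\theta),\qquad D_i=\partial_e\tilde a(u_i),\qquad\bar D=\sum t_iD_i.$$
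By (2) and (3), all harmonics above a fixed degree contribute to $\mathbb E\bar D^2$ at least a fixed fraction of their contribution to $Q$. Hence $\mathbb E\bar D^2\ge cQ-CH/n^2$.

Convexity of $g$ gives $(\arctan\psi_i')'\ge-1$. This has three consequences.

1. If $\max\psi_i\le\tau$, then $\psi_i'^2\le C\tau$ and $\psi_i''\ge-2$.
2. If $\max\psi_i>\tau$, then the circle contains an arc of holes of length $c\sqrt\tau$. So the event $\mathcal B$ that this happens for some $i$ has probability at most $C\sqrt nH$.
3. The total variation of $\arctan\psi_i'$ is at most $4\pi$. Integration by parts against $\tilde a$ shows that $\min(D_i^2,|D_i|)$ has mean at most $C\tau$ on every circle.

Given $u_i$, the variable $D_i$ is a multiple of a coordinate on $S^{n-2}$, and it has bounded variance. Thus $\mathbb E[D_i^2;|D_i|>\ell]=o(Q)$. Combining these facts gives
$$\mathbb E[D_i^2;\mathcal B]\le o(Q)+C\ell H/\sqrt n.$$

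Outside $\mathcal B$, put $\theta=-\bar D/(4\sqrt n)$ and let $k_i$ be the value $k(0)$ of Lemma 6.4 for $\psi_i$ and $R=\sqrt n$. On $\mathcal B$, put $\theta=k_i=0$. Then $\mathbb Ek_i\le CQ/n$ and
$$\log g(u_i+e\tan\theta)\le a(u_i)+c_i,\qquad c_i:=\theta D_i+(\sqrt n+1)\theta^2+k_i.$$
The estimates above give
$$|c_i|\le C\tau,\qquad\mathbb E|c_i|\le\frac{CQ}{\sqrt n},\qquad\mathbb E\sum t_ic_i\le-\frac{cQ}{\sqrt n}+\frac{C\ell H}n.$$

Suppose that no $u_i$ is a hole and that $\Lambda\le1/\ell$. This fails with probability at most $C(H+\ell^2Q)$. Choose $z\in P$ so that $a_i+c_i/2+u_i\cdot z$ does not depend on $i$. Averaging the points $u_i+2z$ and $u_i+e\tan\theta$ and using (13), we obtain
$$W\le1+\sum t_i(a_i+c_i/2)+C\beta(\Lambda+\beta),\qquad\beta=\alpha+\sum|c_i|.$$
We now use $W^{-N}\ge1-N(W-1)$. The last term contributes at most $C(\sqrt{HQ}+H+\sqrt nQ/\ell)$ to the mean. Since $N\beta\le C$, the excluded event costs at most $C(H+\ell^2Q)$. With (12), this gives $\mathbb EW^{-N}\ge1+c\sqrt nQ-C\ell H$. ∎

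### 6.3. Sections

It remains to use the last factor as in (1). For $x\in\mathcal X$, let $E$ be the direction of the affine hull of $x_1,\dots,x_m$, and put $n'=\dim E^\perp=n-m+1$. We fiber $\mathcal X$ by the affine spaces along which only $x_0$ moves, parallel to $E^\perp$.

*Proof of Proposition 6.2.* Fix a small $\eta>0$, and then a small $\varepsilon>0$. Let $x_0'$ be the orthogonal projection of $x_0$ onto the affine hull of $x_1,\dots,x_m$. Let $\omega$ be a Lipschitz cutoff in the shape of $(x_0',x_1,\dots,x_m)$ that equals $1$ near its value for the regular simplex and is supported within distance $\varepsilon$ of that value. Then $\omega$ is constant on fibers. By Lemma 6.3 and Fubini's theorem, it suffices to show the following: for a random rotation of a fiber in the support of $\omega$, the mean ratio of the volumes of the sections of $DK$ and $DB$ is at least $1+cH$.

*Step 1: the Brunn–Minkowski inequality.* The section of $DB$ is a ball. Its boundary points are represented by unit vectors
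$$u_0=v_0+b_0\varphi,\qquad u_i=v_i-b\varphi\quad(i\ge1),$$
where $v_i\in E$ and $\varphi$ runs over the unit sphere of $E^\perp$. For the regular simplex,
$$b_0=1,\quad b=\frac1m,\quad v_0=0,\quad|v_i|^2=1-\frac1{m^2},\quad v_i\cdot v_j=-\frac{m+1}{m^2}\quad(1\le i<j).$$
Since $K=(1-\varepsilon)K+\varepsilon K$, the section of $DK$ contains $(1-\varepsilon)K_0+K_1$, where
$$K_0=\{y\in E^\perp:v_0+y\in K\},\qquad K_1=\{y\in E^\perp:\pi(\varepsilon v_0+y,v_1,\dots,v_m)\in\pi(\varepsilon K\times K^m)\}.$$
For $K=B$ these are balls of radii $b_0$ and $r=\varepsilon b_0+b$. Let $U'$ and $V'$ be the volumes of $K_0$ and $K_1$ relative to these balls, and put $\lambda=r/(b_0+b)$. By the Brunn–Minkowski inequality, the ratio we seek is at least $U'^{1-\lambda}V'^\lambda$.

*Step 2: radial functions.* Suppose that no $u_i$ is a hole and that $\Lambda\le c$. Put $\varrho=C\alpha(\Lambda+\alpha)$; the constants in this step may depend on $\varepsilon$. Solve
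$$a_i+u_i\cdot z=-\varrho\quad(i\ge1),\qquad a_0+u_0\cdot(z+s\varphi)/\varepsilon=-\varrho$$
for $z\in P$ and $s\in\mathbb R$. By (13), $(r+s)\varphi\in K_1$. The relation $\sum t_iu_i=0$ gives $t_0b_0s=-\varepsilon t_0a_0-\sum_{i\ge1}t_ia_i+O(\varrho)$. Hence
$$(1+s/r)^{n'}\ge\prod_{i=0}^mf(u_i)^{q_i}-Cn\varrho,\qquad q_0=\frac{n'\varepsilon}{nb_0r},\quad q_i=\frac{n't_i}{nt_0b_0r}.$$
Similarly, if $u_0$ is not a hole and $\Lambda\le c$, then $K_0$ contains a point $(b_0+s)\varphi$ with $(1+s/b_0)^{n'}\ge f(u_0)^q-Cn\varrho$, where $q=n'/(nb_0^2)$.

Let $f_*$ equal $0$ on holes and $f$ elsewhere, and put
$$U=\mathbb E_\varphi f_*(u_0)^q,\qquad V=\mathbb E_\varphi\prod_if_*(u_i)^{q_i}.$$
A convex set that meets more than half of the rays from the origin contains the origin. Polar integration therefore gives $U'\ge U-\mathcal E$ and $V'\ge V-\mathcal E$, where
$$\mathcal E=C\,\mathbb E_\varphi(n\varrho+\Lambda^2)+C\,\mathbb P_\varphi(\text{some }u_i\text{ is a hole})^2 .$$

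For independent $\varphi,\varphi'$, the inner product $u_i(\varphi)\cdot u_j(\varphi')$ tends to $v_i\cdot v_j$ in probability. So (2), (3), and (4) apply to second moments of $\varphi$-averages. In particular, $\mathbb E\mathcal E\le C(\sqrt{HQ}+Q)+o(H)=o(H)$. As $U$ and $V$ are bounded, Taylor's formula gives
$$\begin{aligned}\mathbb E\,U'^{1-\lambda}V'^\lambda\ge{}&1+\mathbb E[(1-\lambda)(U-1)+\lambda(V-1)]-\tfrac12\lambda(1-\lambda)\mathbb E(U-V)^2\\&-C\,\mathbb E(|U-1|^3+|V-1|^3)-o(H).\end{aligned} \tag{14}$$

*Step 3: expansion.* Put $\mathcal S=\{|f-1|>\eta\}$ and $\phi=(f-1)\mathbf 1_{\mathcal S^c}$. By Corollary 5.2 and hypercontractivity, $\|\phi_l\|_2^2=o(H)$ for $l\le2$. We have $f_*^{q_i}-1=q_i\phi+O(\phi^2+\mathbf 1_{\mathcal S})$, and likewise for $q$, with constants independent of $\eta$ and $\varepsilon$.

Insert this in (14). By (4), every product of at least two factors that involves $\mathbf 1_{\mathcal S}$ has mean $o(H)$. Every term of order at least three in $\phi$ has mean $O(\eta H)$. Up to $o(H)$, the terms with a single factor add up to $\int\Psi\,d\sigma$, where
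$$\Psi=(1-\lambda)\big(f_*^q-1-q(f-1)\big)+\lambda\sum_i\big(f_*^{q_i}-1-q_i(f-1)\big).$$

As $\varepsilon\to0$ and $n\to\infty$, the parameters $\lambda$, $q$, $q_0$, and $q_i$ ($i\ge1$) tend to $1/p$, $1$, $0$, and $m$. Away from holes, $\Psi$ converges uniformly to
$$\tfrac mp\big(f^m-1-m(f-1)\big)\ge\tfrac2p(f-1)^2.$$
On holes, its limit is $\frac1p(m(m-1)-1)+O(e^{-M'/2})$. Thus $\Psi\ge\frac1{2p}(f-1)^2$ on $\mathcal S$ when $M'$ is large and $\varepsilon$ is small.

Up to an error $O(\eta H)$, the remaining terms are
$$\frac{m^3}{2p}\Big[\frac{m-1}m\|\phi\|_2^2+(m-1)\,\mathbb E\,\phi(u_1)\phi(u_2)-\frac1p\,\mathbb E\Big(\sum_{i\ge1}\mathbb E_\varphi\phi(u_i)\Big)^2\Big].$$
Here we dropped $\mathbb E_\varphi\phi(u_0)$, whose second moment is at most $(|v_0|^2+o(1))H$. By (2) and (3), the expression equals
$$\frac{m^2(m-1)}{2p}\sum_{l\ge3}\kappa_{l-1}\|\phi_l\|_2^2+O(\eta H),$$
where
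$$\kappa_j=1-\Big(-\frac1m\Big)^j-\Big(1-\frac1{m^2}\Big)^j+\Big(-\frac{m+1}{m^2}\Big)^j.$$

Note that $\kappa_0=\kappa_1=0$, as affine invariance suggests. For even $j\ge2$ we have $\kappa_j\ge1-(1-m^{-2})^j\ge m^{-2}$. For odd $j\ge3$,
$$\kappa_j\ge1-\Big(1-\frac1{m^2}\Big)^3-\Big(\frac{m+1}{m^2}\Big)^3\ge\frac1{2m^2}.$$
Indeed, the middle expression is $5/32$ for $m=2$, and it is at least $(2.6-0.8)m^{-2}$ for $m\ge3$.

Since $H=\|\phi\|_2^2+\int_{\mathcal S}(f-1)^2d\sigma$, the right side of (14) is at least $1+(c-C\eta-o(1))H$, with $c$ and $C$ independent of $\eta$. A small choice of $\eta$ completes the proof. ∎
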